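\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\n}[1]{\left\Vert #1\right\Vert}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\cl}{cl}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}

\begin{document}
\title{Cutoff and Density of Eigenvalues on Random Cayley Graphs of Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Golubev and Kamber showed that random Schreier graphs of $\SL_2(\F_t)$ on the projective line have an optimal almost-diameter and exhibit cutoff from almost every vertex. We prove this for the Cayley graphs themselves, from every vertex and for any fixed number $l\ge2$ of generators, confirming a prediction of Rivin and Sardari. The result holds for all finite simple groups of Lie type of bounded rank and, from almost every vertex, for the Schreier graph of any proper subgroup. For large fixed $l$ we also prove the full Sarnak-Xue density property. Finally, we prove cutoff modulo almost all primes for every non-elementary finitely generated subgroup of $\SL_2(\Z)$.
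\end{abstract}

\maketitle

\section{Introduction}

In a $(q+1)$-regular graph with $n$ vertices, a typical distance is at least about $\log_q n$, and the simple random walk needs at least about $\frac{q+1}{q-1}\log_q n$ steps to mix. Random Cayley graphs of finite simple groups of Lie type of bounded rank are expanders (\cite{BG,BGGT}), so they attain both bounds up to a constant factor. We show that this factor is $1+o(1)$. We first state the case of $\SL_2$, which is contained in Theorem~\ref{thm:main} and Theorem~\ref{thm:density} below. We write $A$ for the normalized adjacency operator and $\pi$ for the uniform distribution.

\begin{theorem}\label{thm:example}
Fix $l\ge2$ and $\epsilon>0$, and put $q=2l-1$. For a prime power $t$, consider the Cayley graph of $\SL_2(\F_t)$ with respect to $l$ independent uniform elements and their inverses, and let $n=t^3-t$. With probability tending to $1$ as $t\to\infty$:
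\begin{itemize}
\item (Almost-Diameter) All but $\epsilon n^2$ pairs of vertices are at distance at most $(1+\epsilon)\log_q n$.
\item (Cutoff) For every vertex $x_0$, the distance $\n{A^k\delta_{x_0}-\pi}_1$ is at least $2-\epsilon$ when $k<(1-\epsilon)\frac{q+1}{q-1}\log_q n$, and at most $\epsilon$ when $k>(1+\epsilon)\frac{q+1}{q-1}\log_q n$.
\item (Spectral Gap) Every non-trivial eigenvalue of $A$ satisfies
\[
|\lambda|\le\frac{q^{11/12}+q^{1/12}}{q+1}+\epsilon .
\]
\end{itemize}
\end{theorem}

Golubev and Kamber (\cite[Theorem 1.1]{GK}) proved the first two statements for the quotient of this graph with vertex set $P^1(\F_t)$, for $t$ prime and for almost every $x_0$. Their proof uses that a non-trivial word of length $k$ vanishes on the generators with probability $O(k/t)$. This suffices for a graph with $t+1$ vertices, but not for one with about $t^3$ vertices.

Ramanujan graphs have an optimal almost-diameter and exhibit cutoff, by the work of Lubetzky and Peres (\cite{LP}) and of Sardari (\cite{Sar}). Rivin and Sardari (\cite{RS}) conjectured that the graphs of Theorem~\ref{thm:example} are almost-Ramanujan, and on this basis predicted their almost-diameter. Weaker sufficient conditions for cutoff were found in \cite{GK,BL,Alt}, but as far as we know none had been verified for these graphs. Zhu (\cite{Zhu}) recently proved cutoff for random Cayley graphs of arbitrary finite groups, with between $2^{14}\log n$ and $n^{o(1)}$ generators. For a bounded number of generators, the known expansion results, including the explicit ones of Kowalski (\cite{Kow}) and the uniform ones of Becker and Breuillard (\cite{BB}), rest on product theorems and do not give the leading constant of the mixing time. Our proof for random generators uses neither product theorems nor these expansion results.

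We now describe the general setting. Fix $l\ge2$, $q=2l-1$, and a simple, simply connected Chevalley group scheme $\bG\subset\SL_m$ of dimension $d$. For a prime power $t$, let $\F$ be the algebraic closure of $\F_t$ and let
\[
G=\{x\in\bG(\F):\vartheta(x^{(t)})=x\}.
\]
Here $x^{(t)}$ is the entrywise $t$-th power, and $\vartheta$ is the identity, a graph automorphism, or the exceptional isogeny defining the Suzuki and Ree groups. Then $|G|\asymp t^d$. With finitely many exceptions, every finite simple group of Lie type has the form $G/Z(G)$.

Implied constants may depend on $\bG$ and $l$, and $t$ is always large. We write $a\lesssim b$ if $a\le(\log t)^Cb$ for such a constant $C$. The tuple $g=(g_1,\dots,g_l)$ is uniform in $G^l$. For a subgroup $H$, the Schreier graph on $G/H$ joins $x$ to $g_i^{\pm1}x$. We let $A_k$ be the operator that averages over the endpoints of the non-backtracking paths of length $k$.

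\begin{theorem}\label{thm:main}
There is a constant $C$ such that the following holds. Let $H$ be any proper subgroup of $G$ and let $n=[G:H]$. With probability $1-O(1/\log t)$, all but $n/\log n$ vertices $x_0$ of the Schreier graph on $G/H$ satisfy:
\begin{enumerate}
\item $\n{A_k\delta_{x_0}-\pi}_1\le1/\log n$ for every $k\ge\log_q n+C\log\log n$.
\item All but $2n/\log n$ vertices are at distance $\log_q n+O(\log\log n)$ from $x_0$.
\item For fixed real $s$ and $k=\big\lfloor\frac{q+1}{q-1}\log_q n+s\sqrt{\log_q n}\big\rfloor$,
\[
\tfrac12\n{A^k\delta_{x_0}-\pi}_1=\Phi\left(-\frac{(q-1)^{3/2}}{2\sqrt{q(q+1)}}\,s\right)+o(1),
\]
where $\Phi$ is the standard normal distribution function.
\end{enumerate}
If $H$ is normal, and in particular for the Cayley graphs of $G$ and $G/Z(G)$, this holds for every $x_0$.
\end{theorem}

The location, the window and the profile of the cutoff are thus the same as for Ramanujan graphs (\cite{LP}).

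\subsection*{The Sarnak-Xue Density Property}

As in \cite{GK}, the \emph{$p$-value} of $\lambda\in[-1,1]$ is the least $p\in[2,\infty]$ such that $|\lambda|\le(q^{1/p}+q^{1-1/p})/(q+1)$. Let $p_i$ be the $p$-values of the eigenvalues of $A$. The \emph{Sarnak-Xue density property}, modelled on \cite{SX}, is the bound $\#\{i:p_i\ge p\}\ll_\epsilon n^{2/p+\epsilon}$. For random Cayley graphs of $\SL_2(\F_t)$, Golubev and Kamber obtained the exponent $\frac23+\frac2{3p}$ and asked whether the full property holds. We show that it does once $l$ exceeds a constant.

\begin{theorem}\label{thm:density}
Let $\beta=2$ if $q\ge81^d$, and $\beta=d+1$ otherwise. With probability $1-O(1/\log t)$, the Cayley graph of $G$ satisfies, for every $p>2$,
\[
\#\{i:p_i\ge p\}\lesssim|G|^{\beta/p},
\]
and all its non-trivial eigenvalues have $p$-value at most $\beta d/\rk\bG+o(1)$.
\end{theorem}

\subsection*{Fixed Generators}

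The average over the generators can be replaced by an average over the prime. Let $S\subset\SL_2(\Z)$ be a finite symmetric set generating a group which is not virtually solvable, and let $\mu$ be the uniform measure on $S$. Let $\mathfrak h>0$ be its Avez entropy, that is, the limit of $1/k$ times the Shannon entropy of $\mu^{*k}$.

\begin{theorem}\label{thm:fixed}
Along a set of primes $t$ of density one, the simple random walk on the Cayley graph of $\SL_2(\F_t)$ with respect to $S\bmod t$ exhibits cutoff at time $\mathfrak h^{-1}\log|\SL_2(\F_t)|$. If $S$ consists of $l$ free generators and their inverses, then all three conclusions of Theorem~\ref{thm:example} hold along a set of primes of density one.
\end{theorem}

For example, cutoff holds along almost all primes for
$S=\left\{\left(\begin{smallmatrix}1&\pm a\\0&1\end{smallmatrix}\right),\left(\begin{smallmatrix}1&0\\\pm a&1\end{smallmatrix}\right)\right\}$,
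for each $a\ge1$. The result of \cite{GK} covers $a=2$ on the projective line, for all large primes. Averaging over the modulus was used to prove cutoff for affine walks in \cite{EV,BV}.

We do not prove the almost-Ramanujan conjecture. We also leave open the full density property for small $l$, the exceptional vertices in Theorem~\ref{thm:main} when $H$ is not normal, and the exceptional primes in Theorem~\ref{thm:fixed}.

\subsection*{The Non-Concentration Estimate}

The main step is the following inequality. The set $T$ is fixed in advance, while $U$ may depend on the generators.

\begin{theorem}\label{thm:spread}
Let $T\subset G$ be non-empty, and let $\nu_g=A_k1_T/|T|$ on the Cayley graph of $G$, where $k\ll\log t$. For every integer $1\le D\le t$ and every $M\ge1$,
\[
\E_g\max_{U\subset G,\ |U|\le M}\nu_g(U)\lesssim\frac M{D^d}+\left(\frac{\kappa M}{q^k|T|}\right)^{1/2}+\frac Dt,
\qquad\kappa=\min\{|T|,(t/D)^d\}.
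\]
\end{theorem}

To prove it, we show that for generic generators the words of length $k$ impose nearly as many independent conditions as possible on polynomials of degree $D$. As in the zero estimates of transcendence theory (\cite{Phi}), the possible obstructions are subvarieties, and we control them through their stabilizers. These are cyclic, so the walk on the set of subvarieties spreads as fast as the walk on a tree. Points lying on many subvarieties are handled by an incidence bound in the spirit of Guth and Katz (\cite{GuK}) and Walsh (\cite{Wal}). We then show that most independent conditions survive when the generators are specialized. This last step is akin to Gallagher's larger sieve (\cite{Gal}) and to the determinant method.

\subsection*{Structure of the Paper}

In Section~\ref{sec:graphs} we deduce Theorem~\ref{thm:main}, and Theorem~\ref{thm:density} with $\beta=d+1$, from Theorem~\ref{thm:spread}. Section~\ref{sec:hilbert} collects facts on Hilbert functions, and Section~\ref{sec:walks} studies the walk on subvarieties. Theorem~\ref{thm:spread} is proved in Section~\ref{sec:spread}, the case $\beta=2$ of Theorem~\ref{thm:density} in Section~\ref{sec:SX}, and Theorem~\ref{thm:fixed} in Section~\ref{sec:fixed}.

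\section{Cayley and Schreier Graphs}\label{sec:graphs}

In this section we assume Theorem~\ref{thm:spread}. The operator $A_k$ is a polynomial in $A$, depending only on $q$ and $k$. By \cite[Corollary 3.1]{GK}, its value $\lambda^{(k)}$ at a number $\lambda$ of $p$-value $p$ satisfies
\begin{equation}\label{eq:spherical}
|\lambda^{(k)}|\le(k+1)q^{-k/p},\qquad\text{and}\qquad|\lambda^{(k)}|\ge q^{-k/p}\ \text{ if }p>2.
\end{equation}
We also use that every non-trivial irreducible complex representation of $G$ has dimension $\gg t^{\rk\bG}$ (\cite{LS}). In particular, $\log[G:H]\asymp\log t$ for every proper subgroup $H$.

\begin{proof}[Proof of Theorem~\ref{thm:density} with $\beta=d+1$, for all $q$]
Let $n=|G|$, $k=\lceil\log_q n\rceil$, $\nu=A_k\delta_1$ and $\alpha=1/(d+1)\le1/4$. Apply Theorem~\ref{thm:spread} with $T=\{1\}$, with $M\le2n$ a power of two, and with $D\asymp(Mt)^\alpha$. The right hand side is $O((M/n)^\alpha)$. By Markov's inequality and a union bound over $M$, there is $1\le Q\lesssim1$ such that with probability $1-O(1/\log t)$,
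\[
\nu(U)\le Q(|U|/n)^\alpha\qquad\text{for all }U\subset G.
\]
In particular, the $i$-th largest value of $\nu$ is at most $Q(i/n)^\alpha/i$.

For an integer $1\le M\le n$ write $\nu=\nu'+\nu''$, where $\nu'$ consists of the $M$ largest values. Convolution with $\nu'$ has norm at most $Q(M/n)^\alpha$. The squared Hilbert-Schmidt norm of convolution with $\nu''$ is
\[
n\n{\nu''}_2^2\le n^{1-2\alpha}Q^2\sum_{i>M}i^{2\alpha-2}\le\frac{2n}M\,Q^2(M/n)^{2\alpha}.
\]
By Weyl's inequality for singular values, at most $2n/M$ eigenvalues of $A_k$ exceed $2Q(M/n)^\alpha$ in absolute value. Take $M=\lfloor n(q^{-k/p}/(3Q))^{d+1}\rfloor$. Then \eqref{eq:spherical} gives $\#\{i:p_i\ge p\}\lesssim n^{(d+1)/p}$. If this $M$ is zero, the trivial bound $n$ suffices.

The last assertion follows by the multiplicity argument of \cite{SX}, for either value of $\beta$. An eigenspace of $A$ in the functions of mean zero is invariant under right translations and contains no invariant vector. So if its $p$-value is at least $p>2$, then $t^{\rk\bG}\lesssim t^{\beta d/p}$.
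\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k_0=\lceil\log_q n\rceil$. Let $\epsilon(x_0)$ be the mass of $A_{k_0}\delta_{x_0}$ on the vertices where it exceeds $(\log t)^{C_2}/n$. Apply Theorem~\ref{thm:spread} with $k=k_0$, with the coset $x_0$ as $T$, and with
\[
D=\lceil t/(\log t)^{C_1}\rceil,\qquad M=|G|/(\log t)^{C_2}.
\]
We have $q^{k_0}|T|\ge|G|$. Moreover $\epsilon(x_0)=\nu_g(U)$ for $U=\{\nu_g>1/M\}$, and $|U|\le M$. Choosing first $C_1$ and then $C_2$ large, we get $\E_g\epsilon(x_0)\le(\log t)^{-5}$. Hence, with probability $1-O(1/\log t)$, all but $n/\log n$ vertices satisfy $\epsilon(x_0)\le(\log t)^{-2}$. Fix such a vertex. By the previous proof we may assume that the non-trivial eigenvalues of the Cayley graph, and so those of its quotient, have bounded $p$-values.

Let $f$ be a function on $G/H$ of mean zero with $|f|\le2$. For a letter $s\in\{g_i^{\pm1}\}$, let $f_j(x,s)$ be the expected value of $f$ after $j$ more steps of a non-backtracking walk which arrived at $x$ using $s$. Then
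\[
qf_j(x,s)=(q+1)A_jf(x)-f_{j-1}(s^{-1}x,s^{-1}).
\]
By \eqref{eq:spherical} and induction, $\n{f_j(\cdot,s)}_{L^2(\pi)}\ll e^{-cj}$ for a constant $c>0$. Conditioning on the first $k_0$ steps, we get
\[
|A_{k_0+j}f(x_0)|\le\sum_xA_{k_0}\delta_{x_0}(x)\max_s|f_j(x,s)|\ll\epsilon(x_0)+(\log t)^{C_2}e^{-cj}.
\]
This proves (1). Statement (2) follows, since $A_k\delta_{x_0}$ is supported in the ball of radius $k$, and this ball has $O(q^k)$ vertices.

For (3) we argue as in \cite{LP}. We have $A^k=\E A_{R_k}$, where $R_k$ is the distance from the root after $k$ steps of the simple random walk on the $(q+1)$-regular tree. The variable $R_k$ satisfies a central limit theorem with mean $\frac{q-1}{q+1}k$ and variance $\frac{4q}{(q+1)^2}k$. In particular, $|R_k-\log_q n|>(\log n)^{1/4}$ with probability $1-o(1)$. The larger values of $R_k$ contribute measures within $o(1)$ of $\pi$, by (1). The smaller values contribute measures supported in a ball with $o(n)$ vertices. Therefore
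\[
\tfrac12\n{A^k\delta_{x_0}-\pi}_1=\mathbb P(R_k<\log_q n)+o(1),
\]
which gives (3). If $H$ is normal, the graph is vertex-transitive and there are no exceptional vertices.
\end{proof}

\section{Preliminaries on Hilbert Functions}\label{sec:hilbert}

Let $K$ be an algebraically closed field. In this section constants depend only on $N$. For $U\subset K^N$ and an integer $D\ge1$, let $h_D(U)$ be the dimension of the space of functions on $U$ given by polynomials of degree at most $D$. Let $\cl_D(U)$ be the common zero set of the polynomials of degree at most $D$ that vanish on $U$. Then $h_D(\cl_D(U))=h_D(U)$. The degree of a variety, or of a family of irreducible varieties, is the sum of the degrees of its components, or of its members. Recall that an irreducible variety $Y$ is the zero set of polynomials of degree at most $\deg Y$.

The three parts of the next lemma are versions of results in \cite{NW}, \cite{Cha} and \cite{CP}, respectively. We give proofs that are valid in every characteristic.

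\begin{lem}\label{lem:hilbert}
The following hold.
\begin{enumerate}
\item $h_E(U)\le(E/D)^Nh_D(U)$ for $E\ge D$.
\item $h_D(Y)\ll\deg Y\cdot D^{\dim Y}$ for every irreducible variety $Y$.
\item Let $Z$ be the zero set of polynomials of degree at most $D$, and let $V$ be a union of $e$-dimensional components of $Z$. Then $h_D(V)\gg\deg V\cdot D^e$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Fix a graded monomial order. Then $h_E(U)$ counts the monomials of degree at most $E$ outside the initial ideal of $U$, and this set of monomials is closed under taking divisors. A monomial of degree $E$ has $E$ divisors obtained by lowering a single exponent, and each monomial of smaller degree arises in this way at most $N$ times. So $E(h_E-h_{E-1})\le Nh_{E-1}$, and $h_E\le(E/(E-1))^Nh_{E-1}$.

(2) The image of the projective closure of $Y$ under the Veronese embedding of degree $D$ has degree $\deg Y\cdot D^{\dim Y}$ and spans a projective space of dimension $h_D(Y)-1$. The degree of an irreducible variety exceeds its codimension in its span.

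(3) We first claim that for each isolated point $z$ of $Z$, some polynomial of degree at most $ND$ equals $1$ at $z$ and vanishes on the rest of $Z$. Taking generic linear combinations of the equations, choose $f_1,\dots,f_N$ of degree at most $D$ which vanish on $Z$ and have an isolated common zero at $z$. The local algebra $R_z$ is a finite-dimensional direct factor of $R=K[x]/(f_1,\dots,f_N)$. Write
\[
f_i(x)-f_i(y)=\sum_jc_{ij}(x,y)(x_j-y_j),\qquad\deg c_{ij}<D,
\]
and let $\Delta=\det(c_{ij})$. By Cramer's rule, $(x_j-y_j)\Delta=0$ in $R\otimes R$. Hence the map $R_z^*\to R$, $\lambda\mapsto(1\otimes\lambda)\Delta$, is $R$-linear, and so its image lies in $R_z$. The socle of $R_z^*$ is spanned by evaluation at $z$. Its image $\Delta(x,z)$ generates the socle of $R_z$ by Wiebe's lemma (see \cite[Section 2.3]{BH}), and in particular is non-zero. So the map is injective, and by dimension it is onto $R_z$. The identity element of $R_z$ is therefore represented by a polynomial of degree at most $ND$, which proves the claim.

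Now take a generic linear map $K^N\to K^e$. For $y$ in a dense open subset of $K^e$, the fiber over $y$ meets $V$ in $\deg V$ points, none of which lies on another component of $Z$. This open set contains a grid $\Xi_1\times\dots\times\Xi_e$ with $|\Xi_i|=D$. Apply the claim inside each fiber over the grid, and multiply by the Lagrange polynomials of the grid. This separates each of the $\deg V\cdot D^e$ points from the others in degree at most $(N-e)D+eD$. So $h_{ND}(V)\ge\deg V\cdot D^e$, and we conclude by (1).
\end{proof}

Part (3) shows that the components $Y$ of $\cl_D(U)$ satisfy
\begin{equation}\label{eq:closure}
\sum_Y\deg Y\cdot D^{\dim Y}\ll h_D(U).
\end{equation}

\begin{lem}\label{lem:select}
Let $\cY$ be a finite family of irreducible varieties of dimension $e\ge1$, and let $E\ge1$. There is a subfamily $\cI$ with $\deg\cI\cdot E^e\gg h_E(\bigcup\cY)$, such that the points lying on two members of $\cI$ are covered by $(e-1)$-dimensional subvarieties of $\bigcup\cI$ of total degree at most $E\deg\cI$.
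\end{lem}

\begin{proof}
Let $\cI$ be a maximal sequence $Y_1,Y_2,\dots$ in $\cY$ such that for each $i$, some polynomial $f_i$ of degree at most $E$ vanishes on $Y_1,\dots,Y_{i-1}$ but not on all of $Y_i$. By maximality, $h_E(\bigcup\cY)=h_E(\bigcup\cI)$, which is $O(\deg\cI\cdot E^e)$ by Lemma~\ref{lem:hilbert}(2). The varieties $Y_i\cap\{f_i=0\}$ form the required cover, by B\'ezout's theorem.
\end{proof}

\section{Random Walks on Subvarieties}\label{sec:walks}

Let $\bX\subset K^N$ be an irreducible variety, and let $\cV$ be the set of its non-empty irreducible closed subvarieties. Codimensions are taken in $\bX$, and constants may depend on $N$ and on a bound for $\deg\bX$. For integers $D\ge1$ and $\Lambda\ge\deg\bX$, define the weights
\[
\omega_D(Y)=\deg Y\cdot D^{-\codim Y},\qquad\omega(Y)=\omega_D(Y)\,\Lambda^{-(\codim Y)^2},
\]
and extend them additively to families. The quadratic exponent makes a change of dimension in either direction profitable.

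\begin{lem}\label{lem:incidence}
There is an integer $L\ll\log(2D\Lambda)$ with the following property. For every finite $\cY\subset\cV$, the points lying on at least $L$ members of $\cY$ are covered by a finite family $\cY^*\subset\cV$ with $\omega(\cY^*)\ll\omega(\cY)/\Lambda$.
\end{lem}

\begin{proof}
If $\omega(\cY)\ge\Lambda$, take $\cY^*=\{\bX\}$. Otherwise $W=\deg\cY\le D^N\Lambda^{N^2+1}$. Multiplying $L$ by $N+1$, we may assume that all members have the same dimension $e$ and codimension $c$. If $e=0$ or $c=0$, no point lies on two members. Otherwise put $E=D\Lambda^{2c}$ and $Z=\cl_E(\bigcup\cY)\subset\bX$.

By Lemma~\ref{lem:hilbert}(2) and \eqref{eq:closure}, the components of $Z$ of codimension $c'<c$ have total degree $O(WE^{c'-c})$. Put them in $\cY^*$, and discard the members of $\cY$ contained in them. The remaining members are components of $Z$. So by Lemma~\ref{lem:hilbert}(3), the subfamily given by Lemma~\ref{lem:select} carries a positive proportion, bounded below, of their total degree. Remove this subfamily, put the cover of its double points in $\cY^*$, and repeat.

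The process ends after $O(\log 2W)$ rounds, and the varieties of codimension $c+1$ that it produces have total degree at most $WE$. A point not covered by $\cY^*$ lies on at most one member from each round. Finally, each codimension $c'\ne c$ contributes to $\omega(\cY^*)$ at most a constant times
\[
WE^{c'-c}D^{-c'}\Lambda^{-c'^2}=\omega(\cY)\,\Lambda^{-(c'-c)^2}.\qedhere
\]
\end{proof}

By a \emph{walk} on a group $\Gamma$ we mean a stationary Markov chain $\gamma_0,\gamma_1,\dots$ on a finite set $S\subset\Gamma$, whose transition probabilities satisfy $P(s,s')\le2\,\mathbb P(\gamma_1=s')$. Examples are independent steps and the non-backtracking walk on a free group. Let $\mu_j$ be the law of $\gamma_j\cdots\gamma_1$. It acts on functions on any $\Gamma$-set by $\mu_jf(y)=\sum_\gamma\mu_j(\gamma)f(\gamma y)$.

Suppose that $\Gamma$ acts on $\bX$ by automorphisms, and let $\cV'\subset\cV$ be $\Gamma$-invariant. We assume that for some $C_0$ and $\rho>0$, and for all $j\ge0$:
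\begin{itemize}
\item[(a)] $\deg Y\le(j+1)^{C_0}\deg\gamma Y$ for all $Y\in\cV$ and all $\gamma$ in the support of $\mu_j$.
\item[(b)] The norm of $\mu_j$ on $\ell^2(\cV')$ is at most $(j+1)\rho^j$.
\end{itemize}
Constants may now depend also on $C_0$ and $|S|$. Here $t$ is just a large parameter, and we assume throughout that $k$ and $\log D$ are $O(\log t)$.

\begin{prop}\label{prop:walk}
Let $U$ be the union of a finite family $\cY_0\subset\cV$, and let $\eta=\omega_D(\cY_0)$. There is a finitely supported function $a\colon\cV\to[0,\infty)$ such that for every $x\in\bX$,
\[
\mu_k1_U(x)\le\max_{Y\ni x,\ Y\in\cV'}a(Y)+\sum_{Y\ni x,\ Y\notin\cV'}a(Y),
\]
where an empty maximum is zero, and
\[
\sum_{Y\in\cV}\omega_D(Y)a(Y)\lesssim\eta,\qquad\sum_{Y\in\cV'}\omega_D(Y)a(Y)^2\lesssim\rho^{2k}\eta.
\]
\end{prop}

\begin{proof}
Take $\Lambda=\lceil(\log t)^{2C_0+7}\rceil$, and let $L\ll\log t$ be given by Lemma~\ref{lem:incidence}. For a finitely supported $a\ge0$, put
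\[
\n a_1=\sum_{Y\in\cV}\omega(Y)a(Y),\qquad\n a_2^2=\sum_{Y\in\cV'}\omega(Y)a(Y)^2.
\]
By (a), we have $\omega\,\mu_ja\le(j+1)^{C_0}\mu_j(\omega a)$ pointwise, and the same holds with $\sqrt\omega$ in place of $\omega$. Together with (b), this gives
\begin{equation}\label{eq:norms}
\n{\mu_ja}_1\le(j+1)^{C_0}\n a_1,\qquad\n{\mu_ja}_2\le(j+1)^{C_0+1}\rho^j\n a_2.
\end{equation}
Let $a^{(i)}(x)$ be the $i$-th largest of the numbers $a(Y)$ with $x\in Y\in\cV'$, or zero if there are fewer than $i$ of them. Define
\[
\Psi a(x)=\sum_{i=1}^La^{(i)}(x)+\sum_{Y\ni x,\ Y\notin\cV'}a(Y).
\]

We first attach to $a$ a finitely supported function $a^*$ such that
\begin{equation}\label{eq:star}
a^{(L)}(x)\le\max_{Y\ni x}a^*(Y)\quad(x\in\bX),\qquad\n{a^*}_r\ll\Lambda^{-1/2}\n a_r\quad(r=1,2).
\end{equation}
For each of the finitely many integers $i$ such that $a$ takes a value in $[2^i,2^{i+1})$, apply Lemma~\ref{lem:incidence} to $\mathcal L_i=\{Y\in\cV':a(Y)\ge2^i\}$. Put $a^*=\max_i2^{i+1}1_{\mathcal L_i^*}$. The first inequality in \eqref{eq:star} is then clear, and the second follows from
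\[
\n{a^*}_r^r\ll\Lambda^{-1}\sum_i2^{ir}\omega(\mathcal L_i)\ll\Lambda^{-1}\n a_r^r.
\]

Now define $b_0=1_{\cY_0}$ and, for $0\le j<k$,
\[
\bar a_j=2\sum_{i=0}^j\mu_{j+1-i}b_i,\qquad b_{j+1}=|S|L\,(\bar a_j)^*.
\]
We claim that
\begin{equation}\label{eq:b}
\n{b_j}_1\le\eta,\qquad\n{b_j}_2\le\rho^j\eta^{1/2}.
\end{equation}
This holds for $j=0$. If it holds up to $j$, then by \eqref{eq:norms} and \eqref{eq:star} it holds for $j+1$ with an additional factor $O(L(k+1)^{C_0+2}\Lambda^{-1/2})$. This factor is less than $1$ for large $t$.

For functions of a point $y$ of a $\Gamma$-set and of a state $s\in S$, let
\[
Bf(y,s)=\sum_{s'}P(s,s')f(s'y,s').
\]
If $f\ge0$ does not depend on $s$, then $B^jf(\cdot,s)\le2\mu_jf$. Put $a_j=\sum_{i\le j}B^{j-i}b_i$, so that
\[
a_{j+1}=Ba_j+b_{j+1},\qquad Ba_j(\cdot,s)\le\bar a_j.
\]
We prove by induction that
\begin{equation}\label{eq:major}
B^j1_U(x,s)\le\Psi[a_j(\cdot,s)](x).
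\end{equation}
The case $j=0$ is clear. Assume \eqref{eq:major} for $j$, and apply it at $(s'x,s')$ for each $s'\in S$. Translate the varieties that occur back by $s'^{-1}$. We obtain a family $\mathcal Z\subset\cV'$ of at most $|S|L$ varieties through $x$, such that
\[
B^{j+1}1_U(x,s)\le\sum_{Y\in\mathcal Z}Ba_j(Y,s)+\sum_{Y\ni x,\ Y\notin\cV'}Ba_j(Y,s).
\]
Keep the $L-1$ largest terms of the first sum. The other terms add up to at most $|S|L\,\bar a_j^{(L)}(x)$. By \eqref{eq:star}, this is at most $b_{j+1}(Y)$ for a single variety $Y$ through $x$. Whether or not $Y\in\cV'$, the total is at most $\Psi[a_{j+1}(\cdot,s)](x)$. This proves \eqref{eq:major}.

Since $\mu_k1_U$ is an average of the functions $B^k1_U(\cdot,s)$, we may take $a=2L\sum_{i\le k}\mu_{k-i}b_i$. The required bounds follow from \eqref{eq:norms}, \eqref{eq:b} and $\omega_D\le\Lambda^{N^2}\omega$.
\end{proof}

We apply this first to $\bG\subset K^{m^2}$, acting on itself by left translations.

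\begin{cor}\label{cor:zero}
Let $\Gamma\subset\bG(K)$ meet every proper algebraic subgroup in an amenable group. Consider a walk such that $\mu_j$ has norm at most $(j+1)\rho^j$ on $\ell^2(\Gamma)$ for all $j$. Let $T\subset\bG(K)$ be finite and non-empty, with $|Y\cap T|\ll\kappa\deg Y\cdot D^{\dim Y}$ for every irreducible $Y$. Let $\nu$ be the law of $\gamma_k\cdots\gamma_1x$, with $x$ independent and uniform in $T$. Then for every $U\subset\bG(K)$,
\[
\nu(U)\lesssim\frac{h_D(U)}{D^d}+\rho^k\left(\frac{\kappa h_D(U)}{|T|}\right)^{1/2}.
\]
\end{cor}

\begin{proof}
Left translations are linear, so (a) holds with $C_0=0$. Let $\cV'=\cV\setminus\{\bG\}$. The stabilizer in $\bG$ of a member of $\cV'$ is a proper algebraic subgroup. So $\Gamma$ acts on $\cV'$ with amenable stabilizers, $\ell^2(\cV')$ is weakly contained in $\ell^2(\Gamma)$, and (b) holds.

Let $\cY_0$ consist of the components of $\cl_{D\deg\bG}(U)\subset\bG$. By \eqref{eq:closure} and Lemma~\ref{lem:hilbert}(1), $\eta\ll h_D(U)/D^d$. Averaging Proposition~\ref{prop:walk} over $T$ and using the Cauchy-Schwarz inequality, we get
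\[
\nu(U)\le a(\bG)+\Big(\frac1{|T|}\sum_{Y\in\cV'}a(Y)^2|Y\cap T|\Big)^{1/2}\lesssim\eta+\rho^k\left(\frac{\kappa D^d\eta}{|T|}\right)^{1/2}.\qedhere
\]
\end{proof}

Call a finite set $I$ \emph{$D$-independent} if $h_D(I)=|I|$.

\begin{cor}\label{cor:special}
In the setting of Corollary~\ref{cor:zero}, let $\varphi$ be a random map defined on the support $\Omega$ of $\nu$. Assume that $\E|\varphi(I)|\ge(1-\epsilon)|I|$ for every $D$-independent $I\subset\Omega$. Then for every $M\ge1$,
\[
\E\max_{|U|\le M}\nu(\varphi^{-1}U)\lesssim\frac M{D^d}+\rho^k\left(\frac{\kappa M}{|T|}\right)^{1/2}+\epsilon.
\]
\end{cor}

\begin{proof}
Since $\sqrt h\le\sqrt M(1+h/M)$, Corollary~\ref{cor:zero} gives $\nu(V)\le\delta+\tau h_D(V)$ for all $V\subset\Omega$, where
\[
\tau=\delta/M,\qquad\delta\lesssim M/D^d+\rho^k(\kappa M/|T|)^{1/2}.
\]
The function $h_D$ is the rank function of a matroid on $\Omega$. Let $\mathcal P$ be the convex hull of the indicators of its independent sets. By Edmonds' theorem (\cite{Edm}),
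\[
\max\{y(\Omega):y\in\tau\mathcal P,\ y\le\nu\}=\min_{V\subset\Omega}\big(\tau h_D(V)+\nu(\Omega\setminus V)\big)\ge1-\delta.
\]
Hence $\nu=\nu_0+\sum_I\theta_I1_I$, where $\nu_0\ge0$ has mass at most $\delta$, the sets $I$ are $D$-independent, $\theta_I\ge0$ and $\sum\theta_I\le\tau$. If $|U|\le M$, then $|I\cap\varphi^{-1}U|\le M+|I|-|\varphi(I)|$. Therefore
\[
\nu(\varphi^{-1}U)\le2\delta+\sum_I\theta_I\big(|I|-|\varphi(I)|\big).
\]
The last sum does not depend on $U$, and its expectation is at most $\epsilon\sum\theta_I|I|\le\epsilon$.
\end{proof}

\section{Proof of Theorem~\ref{thm:spread}}\label{sec:spread}

Let $F$ be the free group of rank $l$, and let $F(j)$ be the set of its reduced words of length $j$. In this section and the next we use the non-backtracking walk on $F$. Thus $\mu_j$ is uniform on $F(j)$. By Kesten's theorem and \eqref{eq:spherical}, its norm on $\ell^2(F)$ is at most $(j+1)q^{-j/2}$.

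Let $K\supset\F$ be algebraically closed. A tuple $\xi\in\bG(K)^l$ is \emph{generic} if its entries generate a field of transcendence degree $ld$ over $\F$.

\begin{lem}\label{lem:generic}
If $\xi$ is generic, then $w\mapsto w(\xi)$ embeds $F$ in $\bG(K)$, and the image meets every proper algebraic subgroup in a cyclic group.
\end{lem}

\begin{proof}
Over an uncountable algebraically closed extension of $\F$, there is a tuple $\xi'\in\bG^l$ which freely generates a group in which any two non-commuting elements generate a Zariski-dense subgroup. This is a theorem of Breuillard, Green, Guralnick and Tao (\cite{BGGT0}, completed in \cite{BGGT}). A regular function on $\bG^l$ over $\F$ which is non-zero at $\xi'$ is also non-zero at $\xi$. This gives injectivity.

Let $u,v\in F$ be non-commuting. For each $D$, the matrix of values of the monomials of degree at most $D$ on $\langle u,v\rangle$ has rank $h_D(\bG)$ at $\xi'$, and hence at $\xi$. So $\langle u(\xi),v(\xi)\rangle$ is Zariski-dense. The lemma follows, since abelian subgroups of $F$ are cyclic.
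\end{proof}

The finite set $G$ is the zero set of polynomials of degree $O(t)$. Cutting by these equations successively, B\'ezout's theorem gives, for fixed $j$ and every irreducible $Y\subset\bG^j$,
\begin{equation}\label{eq:count}
|Y\cap G^j|\ll\deg Y\cdot t^{\dim Y}.
\end{equation}

\begin{lem}\label{lem:rank}
Let $\mathcal M$ be an $r\times r$ matrix over $\F[\bG^l]$, with entries of degree at most $E$ and non-zero determinant. Then $\E_g\operatorname{rank}\mathcal M(g)\ge r(1-O(E/t))$.
\end{lem}

\begin{proof}
Let $R_j\subset\F[\bG^l]$ consist of the functions of degree at most $j$. By \eqref{eq:count}, a non-zero function of degree $j$ on $\bG$ has $O(jt^{d-1})$ zeros in $G$. Applying this one variable at a time, we find $J\asymp t$ such that no non-zero element of $R_J$ vanishes on $G^l$. We may assume that $E<J$.

Choose $\Xi\subset G^l$ such that the restriction map $R_J\to\F^\Xi$ is bijective. Every left translate of $\Xi$ has the same property. Multiplication by $\mathcal M$ is injective from $R_{J-E}^r$ to $R_J^r$, and the value at $g$ of an element of its image lies in the image of $\mathcal M(g)$. Hence
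\[
\sum_{g\in\Xi}\operatorname{rank}\mathcal M(g)\ge r\dim R_{J-E}.
\]
Averaging over the translates of $\Xi$ and using Lemma~\ref{lem:hilbert}(1), we get
\[
\E_g\operatorname{rank}\mathcal M(g)\ge r\,\frac{\dim R_{J-E}}{\dim R_J}\ge r(1-E/J)^{lm^2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:spread}]
Embed $F$ in $\bG(K)$ using a generic tuple $\xi$. By Lemma~\ref{lem:generic} and \eqref{eq:count}, the hypotheses of Corollary~\ref{cor:zero} hold with $\rho=q^{-1/2}$ and the given $\kappa$. Define $\varphi_g(w(\xi)x)=w(g)x$ for $w\in F(k)$ and $x\in T$. This is well defined since $\xi$ is generic, and it maps $\nu$ to $\nu_g$.

Let $I$ be $D$-independent. Choose $|I|$ monomials of degree at most $D$ whose values on $I$ form an invertible matrix $\mathcal M$. Its entries are elements of $\F[\bG^l]$ of degree $O(kD)$. Points of $I$ with the same image under $\varphi_g$ give equal rows of $\mathcal M(g)$, so $|\varphi_g(I)|\ge\operatorname{rank}\mathcal M(g)$. By Lemma~\ref{lem:rank}, Corollary~\ref{cor:special} applies with $\epsilon=O(kD/t)$.
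\end{proof}

\section{The Density Property for Many Generators}\label{sec:SX}

Assume that $q\ge81^d$, and let $k=\lceil\log_q|G|\rceil$, so that $q^k\asymp t^d$. We now apply Proposition~\ref{prop:walk} to $\bX=\bG^l\times\bG$ over $\F$, with the action $w\cdot(g,x)=(g,w(g)x)$. A word of length $j\ge1$ acts by polynomials of degree $O(j)$, so (a) holds by B\'ezout's theorem. Put $c_0=2d(d+1)$. Let $\cV'$ consist of the varieties of codimension at most $c_0$ that are not of the form $W\times\bG$.

\begin{lem}\label{lem:rate}
Condition (b) holds with $\rho=3q^{-1/2}$.
\end{lem}

\begin{proof}
All the varieties in an orbit in $\cV'$ have the same projection to $\bG^l$. Let $W$ be its closure, and let $\zeta=(\zeta_1,\dots,\zeta_l)$ be a generic point of $W$. Since $W$ has codimension at most $c_0$, for all but at most $c_0$ indices $i$ the entries of $\zeta_i$ have transcendence degree $d$ over $\F(\zeta_1,\dots,\zeta_{i-1})$. These $\zeta_i$ form a generic tuple. Let $F'\subset F$ be generated by the corresponding letters.

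For $Y$ in the orbit, the fiber of $Y$ over $\zeta$ is a non-empty proper closed subset of $\bG$. If $w$ stabilizes $Y$, then $w(\zeta)$ stabilizes this fiber. By Lemma~\ref{lem:generic}, $F'$ acts on the orbit with cyclic stabilizers. So the sum of its generators and their inverses has norm at most $2\sqrt q$, and
\[
(q+1)\n{\mu_1}\le2\sqrt q+2c_0\le3\sqrt q.
\]
Every point of the spectrum therefore has a $p$-value with $q^{-1/p}\le3q^{-1/2}$, and we apply \eqref{eq:spherical}.
\end{proof}

\begin{lem}\label{lem:rich}
There is an integer $L\lesssim1$ such that the following holds for $1\le j\le k$. The pairs $(g,x)\in\bX$ such that $w(g)=x$ for more than $L$ words $w\in F(j)$ lie in a variety $U_j$ of pure codimension $d+1$ and of degree $\lesssim q^{j(d+1)/d}$.
\end{lem}

\begin{proof}
View $F(j)$ as a subset of $\bG(K)$ using a generic tuple, and let $D=\lceil|F(j)|^{1/d}\rceil$. For $V\subset F(j)$ we have $h_D(V)\le|F(j)|$, so Corollary~\ref{cor:zero} with $T=\{1\}$ gives
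\begin{equation}\label{eq:subset}
|V|\lesssim\big(|F(j)|\,h_D(V)\big)^{1/2}.
\end{equation}
For a non-empty $V\subset F(j)$, let $E=\lceil D|F(j)|/|V|\rceil$ and $r=h_E(V)$. By \eqref{eq:closure}, $\cl_E(V)$ has $O(r)$ isolated points. The other points of $V$ form a set $V'$ lying on components of positive dimension. By \eqref{eq:closure} and Lemma~\ref{lem:hilbert}(2),
\[
h_D(V')\ll rD/E\le r|V|/|F(j)|.
\]
Applying \eqref{eq:subset} to $V'$, we get $|V|\lesssim r+(r|V|)^{1/2}$. Hence $|V|\lesssim r$.

The graphs $Y_w=\{(g,w(g))\}\subset\bX$, for $w\in F(j)$, are distinct, of dimension $ld$ and of degree $\lesssim1$. Choose monomials $f_1,\dots,f_r$ of degree at most $E$ which are linearly independent over $K$ on $V$. A function $\sum_ic_i(g)f_i(x)$, with $c_i\in\F[\bG^l]$, vanishes on all $Y_w$ with $w\in V$ only if every $c_i$ is zero. Therefore
\[
h_{2E}\Big(\bigcup_{w\in V}Y_w\Big)\ge r\,h_E(\bG^l)\gg rE^{ld}.
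\]
By Lemma~\ref{lem:select}, there is $I\subset V$ with $|V|\lesssim|I|$, such that the points on two of the graphs $Y_w$, $w\in I$, are covered by varieties of codimension $d+1$ and of total degree $\lesssim E|V|\ll q^{j(d+1)/d}$.

Start with $V=F(j)$, remove $I$, and repeat. The process ends within $L\lesssim1$ rounds. A point on more than $L$ graphs lies on two graphs from the same round.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density} with $\beta=2$]
Fix $g$ for the moment. We select words by induction on their length, starting with the empty word. A reduced word $sw$, with $s$ a letter, is a \emph{candidate} if $w$ was selected. Among the candidates of a given length and a given value in $G$, we select $L$, or all of them if there are fewer, and reject the rest. There are at most $(q+1)L$ such candidates. If a word $w$ of length $j$ is rejected, then $(g,w(g))\in U_j$.

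Every word in $F(k)$ is either selected, or of the form $vw$ with $w\in F(j)$ rejected and $v\in F(k-j)$. Since $F(k-j)$ is symmetric, it follows that
\begin{equation}\label{eq:paths}
A_k\delta_1(x)\lesssim q^{-k}+\sum_{j=1}^kq^{-j}\,\mu_{k-j}1_{U_j}(g,x).
\end{equation}

Fix $j$ and put $i=k-j$. Apply Proposition~\ref{prop:walk} to $\mu_i1_{U_j}$, with $D=\lceil tq^{-i/c_0}\rceil\asymp tq^{-i/c_0}$. By Lemma~\ref{lem:rich}, Lemma~\ref{lem:rate} and the assumption $q\ge9^{2d}$,
\[
\eta\lesssim\frac{q^{j(d+1)/d}}{D^{d+1}}\ll q^{-i-i/(2d)},\qquad\rho^{2i}\le q^{-i+i/(2d)}.
\]
By \eqref{eq:count}, a uniform point $(g,x)$ of $G^l\times G$ lies on $Y$ with probability $O(\omega_D(Y)(D/t)^{\codim Y})$. Since $\mu_i1_{U_j}\le1$, the proposition bounds this function by $\psi_1+\psi_2+\psi_3$, where the three terms are as follows.
\begin{itemize}
\item $\psi_1$ is the maximum over $\cV'$. We have $\E\psi_1^2\lesssim\rho^{2i}\eta\lesssim q^{-2i}$.
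\item $\psi_2$ is the sum over the varieties of codimension greater than $c_0$, truncated at $1$. We have $\E\psi_2^2\le\E\psi_2\lesssim(D/t)^{c_0}\eta\lesssim q^{-2i}$.
\item $\psi_3$ is the sum over the varieties $W\times\bG$. It depends only on $g$, and $\E\psi_3\lesssim\eta\lesssim q^{-i}$.
\end{itemize}
Hence $\E_g\n{\mu_i1_{U_j}(g,\cdot)}_{L^2(\pi)}\lesssim q^{-i}$, and \eqref{eq:paths} gives $\E_g\n{A_k\delta_1}_{L^2(\pi)}\lesssim q^{-k}$. By Markov's inequality, with probability $1-O(1/\log t)$,
\[
\operatorname{tr}A_k^2=|G|^2\n{A_k\delta_1}_{L^2(\pi)}^2\lesssim1.
\]
By \eqref{eq:spherical}, each eigenvalue of $p$-value at least $p>2$ contributes at least $q^{-2k/p}\gg|G|^{-2/p}$ to this trace. This proves the density bound. The bound on the $p$-values follows as in Section~\ref{sec:graphs}.
\end{proof}

\section{\texorpdfstring{Subgroups of $\SL_2(\Z)$}{Subgroups of SL2(Z)}}\label{sec:fixed}

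Let $\Gamma=\langle S\rangle$ be as in Theorem~\ref{thm:fixed}. Constants may depend on the walk. Proper algebraic subgroups of $\SL_2(\mathbb C)$ are virtually solvable, so Corollary~\ref{cor:special} is available.

\begin{lem}\label{lem:primes}
Consider a walk on $\Gamma$ such that $\mu_j$ has norm at most $(j+1)\rho^j$ on $\ell^2(\Gamma)$ for all $j$. Let $t$ be a uniformly chosen prime in $[t_0,2t_0]$. For $k\ll\log t_0$, $1\le D\le2t_0$ and $M\ge1$,
\[
\E_t\max_{U\subset\SL_2(\F_t),\ |U|\le M}(\mu_k\bmod t)(U)\lesssim\frac M{D^3}+\rho^kM^{1/2}+\frac D{t_0}.
\]
\end{lem}

\begin{proof}
Let $I$ be a $D$-independent subset of the support of $\mu_k$, of size $r\ll D^3$. As before, we get a non-singular $r\times r$ matrix $\mathcal M$ of values of monomials. Its entries are integers of size $e^{O(kD)}$, so $\log|\det\mathcal M|\ll rkD$. If $I\bmod t$ has $r-c_t$ elements, then $t^{c_t}$ divides $\det\mathcal M$. So $\sum_tc_t\ll rkD/\log t_0$, and $\E_tc_t\ll rkD/t_0$. Now apply Corollary~\ref{cor:special} with $T=\{1\}$.
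\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
For free generators, Lemma~\ref{lem:primes} replaces Theorem~\ref{thm:spread} with $T=\{1\}$. This is all that Section~\ref{sec:graphs} uses for Cayley graphs, and $\lceil\log_q n\rceil$ takes $O(1)$ values for $t\in[t_0,2t_0]$. This proves the second statement.

For the first statement we need three known facts.
\begin{itemize}
\item If $w_k$ has law $\mu^{*k}$, then $-\frac1k\log\mu^{*k}(w_k)\to\mathfrak h$ in probability (\cite{KV}).
\item The group $\Gamma$ is virtually free, so it has the rapid decay property (\cite{Jol}): a function $f$ supported on words of length at most $J$ acts on $\ell^2(\Gamma)$ with norm at most $(J+1)^{O(1)}\n f_2$.
\item For large primes $t$, the non-trivial eigenvalues of the Cayley graph are bounded away from $\pm1$ (\cite{BG}; see \cite[Appendix E]{BGGT} for the negative ones).
\end{itemize}
Fix a small $\epsilon>0$. By the first fact, at time $\lfloor(1-\epsilon)\mathfrak h^{-1}\log n\rfloor$ all but $o(1)$ of the mass lies on $o(n)$ vertices. This is the lower bound, for all primes.

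For the upper bound, take $\sigma>0$ small in terms of $\epsilon$ and $\mathfrak h$, and then $J$ large. Write $\mu^{*J}=\mu'+\mu''$, where $\mu'$ consists of the atoms of mass at most $e^{-(\mathfrak h-\sigma)J}$. Then $\mu''$ has mass at most $\sigma$. Let $\tilde\mu$ be the probability measure proportional to $\mu'+e^{-\mathfrak hJ}\mu''$. By rapid decay, its norm on $\ell^2(\Gamma)$ is at most $\rho=e^{-(\mathfrak h-2\sigma)J/2}$.

Let $k$ be the least integer with $\rho^{2k}\le t_0^{-3}$. For $\sigma$ small and $t_0$ large,
\[
Jk\le(1+\epsilon)\mathfrak h^{-1}\log n,\qquad e^{2\sigma\mathfrak hJk}\le t_0^{\epsilon/2}.
\]
Expand $(\mu'+\mu'')^{*k}$. The terms with more than $2\sigma k$ factors $\mu''$ have total mass $o(1)$, by the law of large numbers. The sum of the other terms is at most $t_0^{\epsilon/2}\tilde\mu^{*k}$. Apply Lemma~\ref{lem:primes} to independent steps of law $\tilde\mu$, with $D=\lceil t_0^{1-\epsilon}\rceil$ and $M=t_0^{3-4\epsilon}$. Its right hand side is $O(t_0^{-\epsilon})$. So for all but a proportion $o(1)$ of the primes in $[t_0,2t_0]$, the measure $\mu^{*Jk}\bmod t$ gives mass $o(1)$ to every set of size at most $M$.

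For such a prime, this measure is the sum of a measure of mass $o(1)$ and a measure $\nu\le1/M$. We have $\sqrt n\n\nu_2\ll t_0^{2\epsilon}$. By the spectral gap, $O(\epsilon\log t)$ further steps bring the walk within $o(1)$ of $\pi$, with an implied constant depending only on $S$. Letting $\epsilon$ tend to zero slowly enough along the dyadic intervals, we obtain the required set of primes.
\end{proof}

\end{document}
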